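\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,bm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}
\renewcommand\labelenumi{(\roman{enumi})}

\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\Gr{\mathrm{Gr}}
\newcommand\gr{\operatorname{gr}}
\newcommand\CC{\operatorname{CC}}
\newcommand\dv{\operatorname{div}}
\newcommand\bl{{\bm\lambda}}
\newcommand\ba{\mathbf a}
\newcommand\bZ{\mathbf Z}
\newcommand\fS{\mathfrak S}
\newcommand\fo{\mathfrak o}
\newcommand\cV{\mathcal V}
\newcommand\cX{\mathcal X}
\newcommand\sA{\mathscr A}
\newcommand\sC{\mathscr C}
\newcommand\red[1]{{\underline{#1}}}

\begin{document}
\title{Positivity of the dual canonical basis\\ in the Mirković-Vilonen basis}
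\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
Let $G$ be a simply laced complex semisimple group. We prove that in any
tensor product of irreducible representations of $G$, each dual canonical
basis vector is a nonnegative integral combination of Mirković-Vilonen basis
vectors. The coefficients are the generic ranks of a coherent sheaf built
from a simple KLRW module. We also show that the similar sheaves predicted by
Baumann, Kamnitzer and Knutson for modules over preprojective algebras do not
always exist.
\end{abstract}

\section{Introduction}
Let $G$ be a simply connected complex semisimple group and let $N$ be the
unipotent radical of a Borel subgroup. A sequence
$\bl=(\lambda_1,\ldots,\lambda_n)$ of dominant weights determines a tensor
product $V(\bl)=V(\lambda_1)\otimes\cdots\otimes V(\lambda_n)$ of irreducible
representations. This space carries two bases of very different origins:
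\begin{itemize}
\item
The dual of Lusztig's canonical basis \cite{Lusztig}, specialized at $q=1$.
When $G$ is simply laced, it consists of the classes of the simple modules
over a Khovanov-Lauda-Rouquier-Webster (KLRW) algebra
\cite{WebsterCan,WebsterKnot}.
\item
The Mirković-Vilonen (MV) basis \cite{MV,GS,BGL}. It consists of the classes
of certain algebraic cycles in a convolution variety, whose intersection
cohomology is $V(\bl)$ by the geometric Satake correspondence.
\end{itemize}
For $n=1$ and varying $\lambda_1$, each family glues to a basis of $\C[N]$
\cite{BKK}.

Baumann and Demarais \cite{BD} proved that the two bases are equal when
$G=\mathrm{SL}_2$. They are different in a tensor product for $\mathrm{SL}_3$
\cite{FKK} and in irreducible representations of $\mathrm{SO}_8$ and
$\mathrm{SL}_6$ \cite{BGL,BKK}. In the last two examples, a dual canonical
vector is the sum of two MV vectors (\cite{Kamnitzer}, sect.~1.7).

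A general relation was conjectured by Leroux-Lapierre \cite{LL}: in $\C[N]$,
for simply laced $G$, the change of basis should be given by characteristic
cycles of modules over truncated shifted Yangians, and its entries should
therefore be nonnegative integers. He proved the equality of equivariant
multiplicities that this would entail. The prototype of such a statement is
Joseph's work on highest weight modules \cite{Joseph}. We establish the
conjectured positivity, and we do so for all tensor products.

\begin{maintheorem}
Assume that $G$ is simply laced. Each element of the dual canonical basis of
$V(\lambda_1)\otimes\cdots\otimes V(\lambda_n)$ at $q=1$ is a linear
combination of MV basis vectors with nonnegative integer coefficients. The
same holds in $\C[N]$.
\end{maintheorem}

More precisely, to each finite dimensional KLRW module $U$ we attach a
coherent sheaf $\mathcal F_U$ on the convolution variety, and we prove that
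the class of $U$ in $V(\bl)$ is
\begin{equation}\label{eq:Main}
[U]=\sum_{\bZ}\;(\text{generic rank of $\mathcal F_U$ along }\bZ)\;
\langle\bZ\rangle ,
\end{equation}
where $\bZ$ runs over the MV cycles of the same weight as $U$. This sheaf
comes from a filtered module over an algebra of difference operators, so the
change of basis is indeed a characteristic cycle map. Our algebra is adapted
to the projective convolution variety instead of an affine slice, and we do
not compare its characteristic cycles with those of \cite{LL}. We prove
nothing about groups that are not simply laced.

Sheaves on unions of MV cycles were expected from another source. Baumann,
Kamnitzer and Knutson conjectured that any module $M$ over a preprojective
algebra gives such a coherent sheaf, whose sections are the cohomology of the
varieties of submodules of $M[t]/t^g$ (\cite{BKK}, sect.~1.7). Hilburn,
Kamnitzer and Weekes \cite{HKW} constructed sheaves of this kind for modules
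that come from quiver representations. We show that the general conjecture
is false (Theorem~\ref{th:Counter}).

In sect.~\ref{se:Alg}, we turn a KLRW module $U$ into a module $M(U)$ over an
algebra $\sA$ of difference operators. In sect.~\ref{se:MV}, we represent
vectors of $V(\bl)$ by cycles of cones, in such a way that a vector is
determined by one hyperplane section of its cycle. The heart of the paper is
sect.~\ref{se:Geom}. There we locate the characteristic cycle of $M(U)$ by
recognizing the symbols of the generators of $\sA$ as products of vertex
operators, and we compute its hyperplane section by removing a strand.
Sect.~\ref{se:Preproj} contains the counterexample and is independent of the
others.

Several ingredients are adapted from earlier work. The algebra $\sA$ is
modeled on the quantized Coulomb branches of \cite{BFN}, and its generators
are dressed minuscule monopole operators (see also \cite{Weekes}). Its
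classical limit is close to the projective zastava spaces of \cite{MYZ}. The
functor $U\mapsto M(U)$ is a variant of the one in \cite{KTWWY}, and the
removal of a strand has counterparts in \cite{KWWY,MW}. We prove the versions
that we need. The description of the Chevalley generators by hyperplane
sections comes from \cite{BKK}.

\section{Combinatorics and algebra}\label{se:Alg}
From now on $G$ is simply laced. We write $(\alpha_i)_{i\in I}$ for the simple
roots, $Q$ for the root lattice, $\rho$ for the linear form with
$\rho(\alpha_i)=1$, and $(\,,\,)$ for the invariant form with
$(\alpha_i,\alpha_i)=2$. Simple root vectors $e_i$ and highest weight vectors
$v_\lambda\in V(\lambda)$ are normalized as in sect.~\ref{ss:DefMV}, and
$v_\lambda^*$ is the weight vector of $V(\lambda)^*$ dual to $v_\lambda$.

\subsection{Words}
We use \emph{black} letters $i\in I$ and \emph{red} letters
$\red1,\ldots,\red n$. A \emph{word} is a finite sequence of letters in which
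the red letters occur once each, in increasing order. For $n=0$, we agree that
$V(\bl)=\C$. We set
$$\partial_i=e_i:V(\bl)\to V(\bl),\qquad
\partial_{\red n}=\mathrm{id}\otimes v_{\lambda_n}^*:
V(\bl)\to V(\lambda_1,\ldots,\lambda_{n-1}).$$

\begin{lemma}\label{le:Inj}
If $n\geq1$, the maps $\partial_c$ for $c\in I\cup\{\red n\}$ have zero common
kernel.
\end{lemma}
\begin{proof}
A vector killed by all $e_i$ is an $N$-equivariant map
$V(\lambda_n)^*\to V(\lambda_1,\ldots,\lambda_{n-1})$, and $v_{\lambda_n}^*$
generates the $N$-module $V(\lambda_n)^*$.
\end{proof}

A word $\mathbf i=c_1\cdots c_d$ gives a linear form
$\partial_{\mathbf i}=\partial_{c_1}\circ\cdots\circ\partial_{c_d}$ on
$V(\bl)$. By the lemma, these forms span $V(\bl)^*$.

\subsection{Strands}\label{ss:Strands}
Let $|\bl|=\lambda_1+\cdots+\lambda_n$, and fix a weight $\mu$ such that
$\nu=|\bl|-\mu=\sum_i\nu_i\alpha_i$ with all $\nu_i\in\mathbb N$. Let $X$ be a
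set of \emph{strands}: it has $\nu_i$ elements of color $i$ for each $i\in I$,
which form the subset $X_\bullet$, and one element $\red k$ of each red color.
Thus $X$ has $d=\rho(\nu)+n$ elements. Let $\fS$ be the group of permutations
of $X$ that preserve colors. We put $\alpha_r=\alpha_i$ if $r$ has color $i$,
and $\alpha_{\red k}=-\lambda_k$.

Order the colors so that the black ones come first, followed by
$\red1<\cdots<\red n$, and refine this to a total order $<$ on $X$. For
$r\neq s$, set
$$m_{rs}=\begin{cases}
-1&\text{if $r$ and $s$ have the same color,}\\
-(\alpha_r,\alpha_s)&\text{if the colors differ, $r$ is black and $r<s$,}\\
0&\text{otherwise.}\end{cases}$$
This integer depends only on the colors, and is nonnegative when they differ.

An \emph{arrangement} is a list $\omega$ of all the strands whose sequence of
colors is a word. Let $\fo$ be the local ring at the origin of
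$\C[x_r\mid r\in X_\bullet]$, and put $x_r=0$ for red $r$. Let $\mathscr R$ be
the $\C$-linear category whose objects are the arrangements and whose
morphisms are the operators on $\fo$ generated by:
\begin{itemize}
\item multiplication by an element of $\fo$, from $\omega$ to $\omega$;
\item a permutation $\sigma\in\fS$, from $\omega$ to $\sigma\omega$;
\item a crossing from $\omega$ to $\omega'$, where $r$ immediately follows $s$
in $\omega$ and the arrangement $\omega'$ is obtained by exchanging them. It
is $(x_r-x_s)^{m_{rs}}$ if the colors differ, and
$(x_r-x_s)^{-1}(1-(r\,s))$ otherwise.
\end{itemize}
This is the faithful polynomial representation of Webster's algebra
$\widetilde T^{\bl}$ (\cite{WebsterKnot}, chapter~4), localized at the origin
and written with labeled strands.

A \emph{KLRW module of type $(\bl,\mu)$} is a linear functor
$\omega\mapsto U_\omega$ from $\mathscr R$ to finite dimensional vector
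spaces, such that $U_\omega=0$ whenever $\omega$ begins with a black strand.
These are the finite dimensional modules over the tensor product algebra
$T^\bl_\mu$. The $x_r$ act nilpotently on them.

\begin{theorem}[Webster]\label{th:Webster}
For each KLRW module $U$ of type $(\bl,\mu)$, there is a unique vector
$[U]\in V(\bl)_\mu$ such that $\partial_{\mathbf i}[U]=\dim U_\omega$ whenever
$\mathbf i$ is the word of $\omega$. The vectors $[U]$ with $U$ simple form the
dual canonical basis of $V(\bl)_\mu$ at $q=1$.
\end{theorem}

Indeed, \cite{WebsterKnot} identifies the Grothendieck group of projective
modules with $V(\bl)$ in such a way that the projective attached to
$\mathbf i$ represents $\partial_{\mathbf i}$ for the product of the
contravariant forms, and the indecomposable projectives give the canonical
basis (\cite{WebsterCan}, Theorem~A). This also fixes the convention on the
order of the tensor factors.

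Let $c\in I\cup\{\red n\}$ and let $s_0$ be a strand of color $c$. The formula
$(\partial_cU)_\omega=U_{\omega s_0}$ defines a KLRW module for the set of
strands $X\setminus\{s_0\}$. We put $\partial_cU=0$ if there is no such strand.
By construction
\begin{equation}\label{eq:Res}
[\partial_cU]=\partial_c[U].
\end{equation}

\subsection{Residues}
The group $\Z^X\rtimes\fS$ acts on $\C[w]=\C[w_r\mid r\in X]$. We write the
translation by $\gamma$ as $u^\gamma=\prod_ru_r^{\gamma_r}$, so that
$(u^\gamma f)(w)=f(w-\gamma)$. The nontrivial elements that fix a hypersurface
pointwise are the reflections $s_H$ in the \emph{mirrors}
$H=\{w_r-w_s=j\}$, where $j\in\Z$ and $r\neq s$ have the same color. Likewise
$\fS$ acts on $\fo$, with mirrors $x_r=x_s$. The following criterion is in the
style of \cite{GKV}.

\begin{lemma}\label{le:Residue}
In either situation, a finite sum $\psi=\sum_gf_g\,g$ with rational
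coefficients preserves the ring if and only if the only poles of the $f_g$ are
simple poles along mirrors and $f_g+f_{s_Hg}$ is regular along $H$ for all $g$
and all mirrors $H$.
\end{lemma}
\begin{proof}
The condition is sufficient, because
$f_g\,g+f_{s_Hg}\,s_Hg=(f_g+f_{s_Hg})\,g+f_{s_Hg}(s_H-1)g$.
Conversely, fix $g$ and a prime divisor $H$. If $g'g^{-1}$ does not fix $H$
pointwise, choose a polynomial $p$ such that $g(p)-g'(p)$ is nonzero on $H$.
The operator $\psi p-g'(p)\psi$ preserves the ring and has no term in $g'$.
Its coefficients at $g$ and $s_Hg$ are those of $\psi$, multiplied by
functions with the same nonzero restriction to $H$. We may therefore assume
that $\psi$ involves only $g$ and, if $H$ is a mirror, $s_Hg$. It then
suffices to evaluate $\psi$ on $1$ and on $g^{-1}(h)$, where $h$ is an
equation of $H$.
\end{proof}

Let $\mathrm{Inv}(\omega,\omega')$ be the set of pairs $(r,s)$ such that $r$
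follows $s$ in $\omega$ and precedes $s$ in $\omega'$. Let $\Delta\in\fo$ be
the product of the equations of the mirrors.

\begin{lemma}\label{le:Member}
An operator $\psi=\sum_{\sigma\in\fS}f_\sigma\sigma$ is a morphism from $\omega$
to $\omega'$ in $\mathscr R$ if and only if it preserves $\fo$ and each
$f_\sigma$ is divisible in $\fo[\Delta^{-1}]$ by
$$k_\sigma=\prod_{(r,s)\in\mathrm{Inv}(\sigma\omega,\omega')}(x_r-x_s)^{m_{rs}}.$$
\end{lemma}
\begin{proof}
These conditions hold for the generators and are stable under composition.
Conversely, suppose that $\psi\neq0$ satisfies them. Among the $\sigma$ with
$f_\sigma\neq0$, choose one for which
$\ell(\sigma)=|\mathrm{Inv}(\sigma\omega,\omega')|$ is maximal. If $f_\sigma$
has a pole along $x_r=x_s$, then $f_{(r\,s)\sigma}\neq0$ by
Lemma~\ref{le:Residue}. So $\ell((r\,s)\sigma)\leq\ell(\sigma)$, which means
that $\sigma\omega$ and $\omega'$ order $r$ and $s$ differently. Hence
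$f_\sigma\in k_\sigma\fo$. Now $\sigma$, followed by a shortest sequence of
crossings from $\sigma\omega$ to $\omega'$, equals $k_\sigma\sigma$ plus terms
with smaller $\ell$. We subtract from $\psi$ a multiple of this morphism and
conclude by induction.
\end{proof}

\subsection{Difference operators}\label{ss:Diff}
Let $\sC$ be the monoid of all $\ba\in\mathbb N^X$ such that
$a_{\red1}\geq\cdots\geq a_{\red n}$. We call $a_r$ the \emph{height} of $r$.
The \emph{content} of $\ba$ is the list, indexed by the colors, of the sums of
the heights of the strands of each color. Its \emph{degree} is
$(a_{\red1}-a_{\red2},\ldots,a_{\red{n-1}}-a_{\red n},a_{\red n})\in\mathbb N^n$.

Let $\sA$ be the set of finite sums $b=\sum_{\gamma\in\sC}f_\gamma\,u^\gamma$,
with $f_\gamma\in\C(w)$, such that:
\begin{enumerate}
\item $b$ commutes with $\fS$ and preserves $\C[w]^\fS$;
\item if $r$ and $s$ have different colors and $0\leq j<\gamma_r-\gamma_s$,
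then $f_\gamma$ vanishes to order at least $m_{rs}$ along $w_r-w_s=j$.
\end{enumerate}
Let $\epsilon=|\fS|^{-1}\sum_{\sigma\in\fS}\sigma$. By (i), Lemma~\ref{le:Residue}
applies to $b\epsilon$. In particular the $f_\gamma$ have poles only along
mirrors. It follows that (ii) is stable under products. Thus $\sA$ is an
algebra, graded by the content.

Fix an integer $\varkappa\geq d$, to be kept unchanged when strands are
removed. We filter $\sA$ by giving $f\,u^\gamma$ the \emph{order}
$\deg f+\varkappa\sum_r\gamma_r$, where $\deg f$ is the degree of the
numerator minus that of the denominator. Translations do not change the
leading part of $f$. Hence $\gr\sA$ is a subring of the commutative domain
$\C(w)[u]$.

Let $S\subset X$ be a subset whose indicator function $1_S$ lies in $\sC$, let
$\fS_S$ be its stabilizer, and let $f\in\C[w]^{\fS_S}$ be homogeneous. Set
$$\kappa_S=\prod_{r\in S,\ s\notin S}(w_r-w_s)^{m_{rs}},\qquad
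D_S(f)=\sum_{\sigma\in\fS/\fS_S}\sigma(f\kappa_S)\,u^{1_{\sigma S}}.$$
This operator sends $\C[w]^\fS$ to invariant functions with at most simple
poles along mirrors $w_r=w_s$, and invariance excludes such poles. So
$D_S(f)\in\sA$. Its order is positive unless it is a scalar.

\begin{proposition}\label{pr:Gen}
An element of $\sA$ of order at most $e$ is a linear combination of products
of operators $D_S(f)$ whose orders add up to at most $e$. In particular
$\gr\sA$ is finitely generated and $\sA$ is Noetherian.
\end{proposition}
\begin{proof}
Let $b=\sum f_\gamma u^\gamma$ be nonzero of order at most $e$. Choose $\gamma$
of maximal Euclidean norm with $f_\gamma\neq0$. Suppose that $f_\gamma$ has a
pole along $H=\{w_r-w_s=j\}$, the names being chosen so that
$l=\gamma_r-\gamma_s\geq0$. By Lemma~\ref{le:Residue}, the reflection $\gamma'$
of $\gamma$ in $H$ satisfies $\gamma'\neq\gamma$ and $f_{\gamma'}\neq0$. Since
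$\gamma'_r-\gamma'_s=2j-l$, maximality gives $0\leq j<l$. Together with (ii),
this shows that $f_\gamma=p\,\kappa_\gamma$, where
$$\kappa_\gamma=\prod_{r\neq s}\ \prod_{0\leq j<\gamma_r-\gamma_s}
(w_r-w_s-j)^{m_{rs}}$$
and $p$ is a polynomial, invariant under the stabilizer $\fS_\gamma$.

If $\gamma=0$, then $b=p$ and we use $S=\varnothing$. Otherwise let
$S_1\supset\cdots\supset S_h$ be the nonempty sets
$S_j=\{r\mid\gamma_r\geq j\}$, $j\geq1$. The shifts that occur in
$D_{S_1}(p_1)\cdots D_{S_h}(p_h)$ are sums $\sum_j1_{S'_j}$ with
$S'_j\in\fS S_j$. The squared norm of such a sum is
$\sum_{j,k}|S'_j\cap S'_k|$. It is smaller than that of $\gamma$ unless the
$S'_j$ are nested, in which case the sum lies in $\fS\gamma$. The coefficient
of $u^\gamma$ in this product is thus
$$\kappa_\gamma\prod_{j=1}^hp_j\bigl(w-1_{S_1}-\cdots-1_{S_{j-1}}\bigr).$$
The subalgebras $\C[w]^{\fS_{S_j}}$ generate $\C[w]^{\fS_\gamma}$, as one sees
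with power sums. By induction on $\deg p$, a linear combination of such
products with $\sum_j\deg p_j\leq\deg p$ has coefficient $f_\gamma$ at
$u^\gamma$. In each of them the orders add up to at most $e$. Subtracting this
combination from $b$ removes the orbit of $\gamma$ and otherwise affects only
shifts of smaller norm, so the process terminates.

Finite generation follows, because $D_S(f)$ is $\C[w]^\fS$-linear in $f$ and
$\C[w]^{\fS_S}$ is a finite $\C[w]^\fS$-module.
\end{proof}

The operator $F=D_X(1)=u^{1_X}$ will play a special role. Conjugation by $F$
is an automorphism of $\sA$ which induces the identity on $\gr\sA$.

\subsection{Modules}\label{ss:Mod}
Let $\omega(\ba)$ be the arrangement that lists the strands by decreasing
height, ties being broken by $<$. For $r<s$, the strand $r$ precedes $s$ in
$\omega(\ba)$ exactly when $a_r\geq a_s$.

Consider $\bigoplus_{\ba\in\Z^X}\C(x)$. Let a function $f(w)$ with poles only
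along mirrors act on the summand $\ba$ by $f(\ba+x)$. Let $u^\gamma\sigma$ send
the summand $\ba$ to the summand $\sigma\ba+\gamma$ by means of $\sigma$. These
rules respect the commutation relations. For $b=\sum f_\gamma u^\gamma$ in
$\sA$, the matrix entries of $b\epsilon$ are
\begin{equation}\label{eq:Entry}
b_{\ba',\ba}=\frac1{|\fS|}\sum_{\sigma\in\fS}f_{\ba'-\sigma\ba}(\ba'+x)\,\sigma .
\end{equation}

Let $\ba\in\sC$. Then $b_{\ba',\ba}=0$ unless $\ba'\in\sC$, and we claim that
$b_{\ba',\ba}$ is a morphism from $\omega(\ba)$ to $\omega(\ba')$. It collects
the terms of $b\epsilon$ indexed by the elements $g$ with $g\ba=\ba'$. This set
is stable under the reflections in the mirrors through $\ba'$, so
$b_{\ba',\ba}$ preserves $\fo$ by Lemma~\ref{le:Residue}. Next, let
$\gamma=\ba'-\sigma\ba$ and let
$(r,s)\in\mathrm{Inv}(\sigma\omega(\ba),\omega(\ba'))$ with $m_{rs}>0$. Then
$0\leq a'_r-a'_s<\gamma_r-\gamma_s$. Condition (ii), applied before the red
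variables are specialized, thus provides the divisibility required in
Lemma~\ref{le:Member}.

Let $U$ be a KLRW module. The matrices \eqref{eq:Entry} act on
$\bigoplus_{\ba\in\sC}U_{\omega(\ba)}$, multiplicatively in $b$. The group
$\fS$ acts too, through the morphisms
$\sigma:\omega(\ba)\to\omega(\sigma\ba)$, and $b=1$ acts by $\epsilon$. We
obtain an $\sA$-module
$$M(U)=\Bigl(\,\bigoplus_{\ba\in\sC}U_{\omega(\ba)}\Bigr)^{\fS}
=\bigoplus_{\ba\in\sC/\fS}M(U)_\ba,\qquad
M(U)_\ba\cong\bigl(U_{\omega(\ba)}\bigr)^{\fS_\ba}.$$
The functor $M$ is exact. The spaces $M(U)_\ba$ are the generalized eigenspaces
of $\C[w]^\fS$, so every subquotient inherits this decomposition. If
$M(U)_\ba\neq0$, all black heights are less than $a_{\red1}$. Hence the part
$M(U)_{\mathbf g}$ of degree $\mathbf g\in\mathbb N^n$ is finite dimensional.
Finally $F$ maps $M(U)_\ba$ bijectively onto $M(U)_{\ba+1_X}$.

\begin{proposition}\label{pr:FinGen}
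The $\sA$-module $M(U)$ is finitely generated.
\end{proposition}
\begin{proof}
Suppose that for some $h\geq0$ no strand has height $h$ in $\ba$, and that
$S=\{r\mid a_r>h\}$ is not empty. Then $\ba^-=\ba-1_S$ belongs to $\sC$ and has
the same arrangement and the same stabilizer as $\ba$. Comparing norms, we see
that $S$ is the only $S'\in\fS S$ with $\ba-1_{S'}\in\fS\ba^-$. The component
$M(U)_{\ba^-}\to M(U)_\ba$ of $D_S(1)$ is therefore multiplication by
$\kappa_S(\ba+x)$, a unit of $\fo$. So $M(U)$ is generated by the spaces
$M(U)_\ba$ for which there is no such $h$, and these are finite in number.
\end{proof}

\section{The Mirković-Vilonen basis}\label{se:MV}
\subsection{Definition and normalization}\label{ss:DefMV}
We follow \cite{MV,BGL}. Let $\Gr$ be the affine Grassmannian of the Langlands
dual group $G^\vee$, with loop variable $z$. The invariant form identifies the
roots of $G^\vee$ with those of $G$. Let $N^\vee$ and $N^{-,\vee}$ be the
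positive and negative maximal unipotent subgroups. A weight $\eta$ gives a
point $L_\eta=z^\eta L_0$ of $\Gr$. Its orbit under the loop group of
$N^{-,\vee}$ is denoted by $T_\eta$, and
$\overline{T_\eta}=\bigsqcup_{\eta'\geq\eta}T_{\eta'}$.

The convolution variety $\cX$ consists of the chains $P=(P_1,\ldots,P_n)$ in
$\Gr$ such that each pair $(P_{k-1},P_k)$ has relative position at most
$\lambda_k$, where $P_0=L_0$. Its intersection cohomology is $V(\bl)$. The
locus $\{P_n\in T_\mu\}$ has pure dimension $\rho(\nu)$, and its irreducible
components are the MV cycles of weight $\mu$. Their fundamental classes, taken
in the open stratum of $\cX$, define the MV basis vectors
$\langle\bZ\rangle\in V(\bl)_\mu$. The closures $\overline\bZ$ are the
components of dimension $\rho(\nu)$ of the projective variety
$$\cX_\mu=\bigl\{P\in\cX\bigm|P_n\in\overline{T_\mu}\bigr\},$$
whose other components have smaller dimension.

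Let $\mathscr O(1)$ be the line bundle of level one on $\Gr$. The cup product
with its first Chern class is the action of a principal nilpotent element
$\sum_ie_i$ of the Lie algebra of $G$ (\cite{Ginzburg,YunZhu}; \cite{BKK},
sect.~4). As in \cite{BKK}, this is our choice of the $e_i$, and $v_\lambda$ is
the class of the MV cycle $\{L_\lambda\}$.

\subsection{Cones}
The basic representation of the affine Lie algebra of $G^\vee$ is the lattice
vertex algebra
$$\cV=\C[\alpha_i(-m)\mid i\in I,\ m\geq1]\otimes
\bigoplus_{\beta\in Q}\C\,\mathsf e^\beta$$
with vacuum $\mathbf 1=\mathsf e^0$ \cite{FK,FBZ}. The map
$gL_0\mapsto\C\,g\mathbf1$ is a closed embedding $\Upsilon$ of the neutral
component of $\Gr$ in $\mathbb P(\cV)$, and the hyperplane bundle restricts to
$\mathscr O(1)$. We have $\Upsilon(L_{-\beta})=\C\,\mathsf e^\beta$. Therefore
\begin{equation}\label{eq:Weights}
P\in T_{-\beta}\ \Longrightarrow\ \Upsilon(P)\text{ is spanned by }
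\mathsf e^\beta+(\text{vectors of weights}<\beta).
\end{equation}

For $P\in\cX$, let $\ell_k(P)=\Upsilon(z^{-\lambda_1-\cdots-\lambda_k}P_k)$.
The \emph{cone} over a closed subset $Z\subset\cX$ is
$$\widehat Z=\bigcup_{P\in Z}\ell_1(P)\times\cdots\times\ell_n(P)\ \subset\cV^n.$$
It is a closed subvariety of dimension $\dim Z+n$ in a finite dimensional
subspace, and it determines $Z$. To $v=\sum c_\bZ\langle\bZ\rangle\in V(\bl)_\mu$
we attach the $d$-dimensional cycle
$\widehat v=\sum c_\bZ\bigl[\,\widehat{\overline\bZ}\,\bigr]$. The map
$v\mapsto\widehat v$ is a bijection from $V(\bl)_\mu$ onto the space of
$d$-cycles on $\widehat{\cX_\mu}$ with complex coefficients.

\subsection{A hyperplane section}
We write points of $\cV^n$ as $(\tau_1,\ldots,\tau_n)$ and identify $\cV^{n-1}$
with $\{\tau_n=0\}$. Let $\overline F$ be the linear form on $\cV^n$ that gives
the coefficient of $\mathsf e^\nu$ in $\tau_n$.

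\begin{proposition}\label{pr:Section}
Assume $n\geq1$. The form $\overline F$ vanishes identically on no
$d$-dimensional component of $\widehat{\cX_\mu}$, and for $v\in V(\bl)_\mu$,
$$\dv(\overline F)\cdot\widehat v=\sum_{c\in I\cup\{\red n\}}
\widehat{\partial_cv}.$$
The left-hand side determines $v$.
\end{proposition}
\begin{proof}
The form $\overline F$ defines a section $s$ of $\ell_n^{-1}$ on $\cX$. By
\eqref{eq:Weights}, its zero set in $\cX_\mu$ is
$\partial\cX_\mu=\bigcup_i\cX_{\mu+\alpha_i}$. This gives the first assertion.
Let now $v=\langle\bZ\rangle$.

We compute $e_iv$ as is done in \cite{BKK} for $n=1$. Let $\mathcal I$ be the
intersection cohomology complex of $\cX$. By \cite{MV}, sect.~3, forgetting
supports gives isomorphisms
$$H^{2\rho(\mu)}_{\cX_\mu}(\cX,\mathcal I)\cong V(\bl)_\mu,\qquad
H^{2\rho(\mu)+2}_{\partial\cX_\mu}(\cX,\mathcal I)\cong
\bigoplus_iV(\bl)_{\mu+\alpha_i}.$$
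The canonical morphism from $\mathcal I$ to the shifted dualizing complex maps
these groups to $H_{2\rho(\nu)}(\cX_\mu)$ and
$H_{2\rho(\nu)-2}(\partial\cX_\mu)$. It sends each MV basis vector to the
fundamental class of the closure of its cycle, as we see by restricting to the
open stratum. It also commutes with the product by the Chern class of
$\ell_n^{-1}$ localized by $s$. On $V(\bl)$ this product is $\sum_ie_i$, and in
homology it is the intersection with the divisor of $s$ (\cite{Fulton},
sect.~19.1). So the divisor of $s$ on $\overline\bZ$ is the combination of
closures of MV cycles that represents $\sum_ie_iv$.

Next, $\bZ$ is the closure of a twisted product of an MV cycle $\bZ'$ for
$(\lambda_1,\ldots,\lambda_{n-1})$, the base, and an MV cycle $Z_n$ for
$\lambda_n$, the fiber. Moreover
$\langle\bZ\rangle-\langle\bZ'\rangle\otimes\langle Z_n\rangle$ involves in the
last factor only weights smaller than that of $Z_n$ (\cite{BGL},
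Proposition~2.2 and Theorem~5.13; see also \cite{BD}, sect.~3). Hence
$\partial_{\red n}v$ is $\langle\bZ'\rangle$ if $Z_n=\{L_{\lambda_n}\}$, and is
zero otherwise. In the latter case $\dim Z_n>0$. In both cases
$\partial_{\red n}v$ is represented by $\mathrm{pr}_*[\overline\bZ]$, where
$\mathrm{pr}$ forgets $P_n$.

Let $E$ be the total space of $\ell_1\oplus\cdots\oplus\ell_n$ over
$\overline\bZ$. It maps properly and birationally onto the cone over
$\overline\bZ$. The divisor of $\overline F$ on $E$ is the pullback of the
divisor of $s$, plus the subbundle $\{\tau_n=0\}$. The direct images of these
two terms are $\sum_i\widehat{e_iv}$ and the cone over
$\mathrm{pr}_*[\overline\bZ]$. This proves the formula.

Cycles that belong to different $c$ have no common component. So the sum
determines each $\partial_cv$, and then $v$ by Lemma~\ref{le:Inj}.
\end{proof}

\section{Geometry}\label{se:Geom}
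\subsection{Notation}
For $S\subset X_\bullet$, let $\alpha_S=\sum_{r\in S}\alpha_r$, and let
$p_{i,m}(S)$ be the sum of the $w_r^m$ over the strands $r\in S$ of color $i$.
Products of vertex operators will be taken in the order $<$, and their matrix
coefficients regarded as rational functions. The standard formula for such
products (\cite{FBZ}, chapter~5) reads
$$\prod_{r\in S}Y(\mathsf e^{\alpha_r},w_r)\,\mathbf1=\pm
\prod_{\substack{r,s\in S\\r<s}}(w_r-w_s)^{(\alpha_r,\alpha_s)}\,
\exp\Bigl(\sum_{i,m}p_{i,m}(S)\frac{\alpha_i(-m)}m\Bigr)\mathsf e^{\alpha_S},$$
where the sign depends only on $\alpha_S$. We may therefore identify the graded
dual of $\cV$ with
$\cV^\vee=\C[p_{i,m}]\otimes\bigoplus_\beta\C\,\mathsf e_\beta$ in such a way that
\begin{equation}\label{eq:Vertex}
\Bigl\langle\xi,\prod_{r\in S}Y(\mathsf e^{\alpha_r},w_r)\,\mathbf1\Bigr\rangle
=\xi(S)\prod_{\substack{r,s\in S\\r\neq s}}(w_r-w_s)^{-m_{rs}}.
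\end{equation}
Here, for $\xi=f\,\mathsf e_\beta$, we set $\xi(S)=f(p_{i,m}(S))$ if
$\alpha_S=\beta$, and $\xi(S)=0$ otherwise.

For $0\leq k\leq n$, let $[k]=\{\red1,\ldots,\red k\}$ and
$$D_k(\xi)=\sum_{S\subset X_\bullet}\xi(S)\,\kappa_{S\cup[k]}\,u^{1_{S\cup[k]}}
\ \in\sA .$$
We write $\overline D_k(\xi)\in\gr\sA$ for the same expression in commuting
variables; it is the symbol of $D_k(\xi)$ when $\xi$ is a monomial. The
$p_{i,m}(S)$ generate $\C[w]^{\fS_S}$ over $\C[w]^\fS$. So
Proposition~\ref{pr:Gen} remains true if we take as \emph{generators} the
homogeneous elements of $\C[w]^\fS$ and the $D_k(\xi)$ with $\xi$ a monomial.

The maps $\overline D_1,\ldots,\overline D_n$ define a homomorphism to $\gr\sA$
from the ring $\mathscr P=\mathrm{Sym}(\cV^\vee)^{\otimes n}$ of polynomial
functions on $\cV^n$. Since $F=D_n(\mathsf e_\nu)$, it sends $\pm\overline F$ to
the symbol of $F$.

Let $M$ be a subquotient of a module $M(U)$, with a good filtration compatible
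with the content. The components of $\gr M$ of given degree are finite
dimensional, and finitely many of them generate $\gr M$. It follows that the
degree zero part of $\gr\sA$ acts through a finite dimensional quotient, in
which its homogeneous elements of positive order are nilpotent. It also follows
that all but finitely many monomials $\xi$ give operators $\overline D_k(\xi)$
that act by zero. Thus $\gr M$ is finite over $\mathscr P$ and defines a
coherent sheaf on a finite dimensional subspace of $\cV^n$. Its support is the
image of the support of $\gr M$ in $\operatorname{Spec}\gr\sA$.

If this support has dimension at most $e$, let $\CC_e(M)$ be the $e$-dimensional
cycle of the sheaf. It is effective, independent of the good filtration, and
additive in exact sequences (\cite{HTT}, appendix~D). The variables of
$\mathscr P$ increase the total height $\sum_ra_r$. So the support has dimension
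at most $e$ as soon as the part of $M$ of total height at most $h$ has dimension
$O(h^e)$.

\subsection{A first example}
Take $G=\mathrm{SL}_2$, $\bl=(\varpi,\varpi)$ and $\mu=0$, so that
$X=\{r,\red1,\red2\}$. Let $U$ be the simple module with $U_\omega=\C$ for
$\omega=\red1\,r\,\red2$ and $U_\omega=0$ otherwise. In the notation of
\cite{BD}, $[U]=x_{-+}-x_{+-}$.

The module $M(U)$ has a basis indexed by the triples
$a_{\red1}>a_r\geq a_{\red2}\geq0$. It is freely generated by the triple
$(1,0,0)$ under the commuting operators
$$D_1(\mathsf e_0)=u_{\red1},\qquad
D_1(\mathsf e_\alpha)=(w_r-w_{\red2})\,u_ru_{\red1},\qquad
D_2(\mathsf e_\alpha)=F,$$
and $D_2(\mathsf e_0)$ kills this generator. The characteristic cycle is the
linear space $(\C\mathbf1\oplus\C\mathsf e^\alpha)\times\C\mathsf e^\alpha$. This
is the cone over the projective line $\{P_2=L_0\}$, which is the MV cycle of
$[U]$ according to \cite{BD}.

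\subsection{Finding the support}
Let $K=\C(\!(t)\!)$ and let $(w_r)_{r\in X}$ be distinct elements of
$t\,\C[\![t]\!]$. Let $\mathcal G$ be the Beilinson-Drinfeld Grassmannian over
$\C[\![t]\!]$ which classifies $G^\vee$-bundles on $\mathbb P^1$ trivialized away
from the sections $z=w_r$. It is ind-proper, its special fiber is $\Gr$, and
its generic fiber is a product of affine Grassmannians indexed by $X$. So each
$K$-point $\mathsf P=(\mathsf P_r)$ has a limit $\lim\mathsf P\in\Gr$.

Let $E_\alpha$ be the root vector of $G^\vee$ such that
$(E_\alpha z^{-1})\mathbf1=\mathsf e^\alpha$. For $y\in K^{X_\bullet}$, let
$\mathsf P(y)$ be the $K$-point with component
$\exp\bigl(y_rE_{\alpha_r}/(z-w_r)\bigr)L_0$ at each black strand $r$ and
component $L_0$ at each red strand. Set
$$\tau(y)=\prod_{r\in X_\bullet}\bigl(1+y_rY(\mathsf e^{\alpha_r},w_r)\bigr)\mathbf1
\ \in\operatorname{Hom}(\cV^\vee,K).$$
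The next lemma is a form of the classical vertex operator formula for solitons.

\begin{lemma}\label{le:Soliton}
There is an integer $m$ such that $t^m\tau(y)$ takes values in $\C[\![t]\!]$ and
its specialization at $t=0$ spans the line $\Upsilon(\lim\mathsf P(y))$.
\end{lemma}
\begin{proof}
We may replace $G^\vee$ by its simply connected cover $H$. Kashiwara's flag
scheme $H(\!(z^{-1})\!)/H[z]$ classifies $H$-bundles on $\mathbb P^1$
trivialized on the formal neighborhood of $\infty$. It maps to
$\operatorname{Proj}\mathrm{Sym}(\cV^\vee)$ by $g\mapsto g\mathbf1$
\cite{Kashiwara}. Restricting trivializations, we obtain a morphism
$\mathcal G\to\operatorname{Proj}\mathrm{Sym}(\cV^\vee)$ which is $\Upsilon$ on
the special fiber. It suffices to prove that it sends $\mathsf P(y)$ to the line
spanned by $\tau(y)$.

Let $R$ be the ring of functions in $K(z)$ whose finite poles are among the
$w_r$, $r\in X_\bullet$. By partial fractions and induction on the height of
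roots, $\mathsf P(y)$ is the translate of the base point by some
$g\in N^\vee(R)$. This $g$ is a product of elements $\exp(\phi E_\alpha)$ with
$\phi\in R$. The image of $\mathsf P(y)$ is the line through $g\mathbf1$, where
$g$ is expanded at $\infty$.

Define $\Phi:\cV^{\otimes X_\bullet}\otimes K\to\operatorname{Hom}(\cV^\vee,K)$
by $\Phi(\bigotimes_rv_r)=\prod_rY(v_r,w_r)\mathbf1$. Let $\phi E_\alpha$ act
on the source through the sum of its expansions at the points $w_r$, and on the
target through its expansion at $\infty$. The residue theorem for the form
$\phi(z)\,\langle\xi,Y(\mathsf e^\alpha,z)\prod_rY(v_r,w_r)\mathbf1\rangle\,dz$
says that $\Phi$ intertwines these actions. They are locally nilpotent on the
source and on $\cV^\vee\otimes K$, so $\Phi$ commutes with $g$. At level one,
$\exp(yE_\alpha z^{-1})\mathbf1=\mathbf1+y\,\mathsf e^\alpha$. Therefore
$$g\mathbf1=\Phi\bigl(g\cdot\mathbf1^{\otimes X_\bullet}\bigr)
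=\Phi\Bigl(\bigotimes_r(\mathbf1+y_r\mathsf e^{\alpha_r})\Bigr)=\tau(y).
\qedhere$$
\end{proof}

\begin{proposition}\label{pr:Support}
The support of $\gr M(U)$ is contained in $\widehat{\cX_\mu}$.
\end{proposition}
\begin{proof}
Let $\chi:\gr\sA\to\C$ be a point of the support. By nilpotency, $\chi$ kills the
homogeneous elements of positive order in $\C[w]^\fS$, and
$\chi\circ\overline D_0$ is the vacuum $\mathbf1$.

The variety of pairs $(w,u)$ with distinct $w_r$ and nonzero $u_r$ maps
dominantly to $\operatorname{Spec}\gr\sA$. So it has a $K$-point $(w,u)$ whose
image tends to $\chi$ as $t\to0$. The symmetric functions of the $w_r$ tend to
zero, whence $w_r\in t\,\C[\![t]\!]$. Let $\tau_k\in\operatorname{Hom}(\cV^\vee,K)$
be the value of $\overline D_k$ at this $K$-point. It takes values in
$\C[\![t]\!]$, and $(\tau_1(0),\ldots,\tau_n(0))$ is the image of $\chi$ in
$\cV^n$. Since $m_{rs}=0$ for red $r$, equation \eqref{eq:Vertex} gives
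$$\tau_k=u_{\red1}\cdots u_{\red k}\;\tau\bigl(y^{(k)}\bigr),\qquad\text{where}\quad
y^{(k)}_r=u_r\prod_{s\notin[k]\cup\{r\}}(w_r-w_s)^{m_{rs}}.$$
Note that
\begin{equation}\label{eq:Rescale}
y^{(0)}_r=y^{(k)}_r\prod_{j\leq k}(w_r-w_{\red j})^{(\alpha_r,\lambda_j)}.
\end{equation}

The loop $h_k=\prod_{j\leq k}(z-w_{\red j})^{\lambda_j}$ acts on $\mathcal G$, and
acts on the special fiber as $z^{\lambda_1+\cdots+\lambda_k}$. Set
$\mathsf P^{(k)}=h_k\,\mathsf P(y^{(k)})$ and $P_k=\lim\mathsf P^{(k)}$. By
Lemma~\ref{le:Soliton},
$$\tau_k(0)\in\Upsilon\bigl(z^{-\lambda_1-\cdots-\lambda_k}P_k\bigr).$$
As $\tau_0(0)=\mathbf1$, we have $P_0=L_0$.

By \eqref{eq:Rescale}, the black components of $\mathsf P^{(k)}$ do not depend on
$k$. Its component at $\red j$ is $L_{\lambda_j}$ if $j\leq k$ and $L_0$
otherwise. Hence $\mathsf P^{(k)}$ is a modification of $\mathsf P^{(k-1)}$ of
type $\lambda_k$ at $z=w_{\red k}$. Modifications of type at most $\lambda_k$ form
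a proper family, so $(P_{k-1},P_k)$ has relative position at most $\lambda_k$.
Thus $P=(P_1,\ldots,P_n)$ lies in $\cX$.

Finally $\tau(y^{(n)})$ involves only the weights $\alpha_S\leq\nu$. By
Lemma~\ref{le:Soliton} the same is true of $\ell_n(P)$, and \eqref{eq:Weights}
shows that $P_n\in\overline{T_\mu}$.
\end{proof}

\subsection{Multiplicities, I}
In this section and the next, we assume $n\geq1$ and write $M=M(U)$. The subspace
$FM$ is a submodule. We compute the characteristic cycle of $M/FM$ in two ways.

\begin{proposition}\label{pr:MultI}
$\CC_{d-1}(M/FM)=\dv(\overline F)\cdot\CC_d(M)$.
\end{proposition}
\begin{proof}
By Propositions~\ref{pr:Section} and~\ref{pr:Support}, the kernel and the cokernel
of $\overline F$ on $\gr M$ have support of dimension at most $d-1$. We denote by
$[\,\cdot\,]$ the $(d-1)$-cycle of such a module. By \cite{Fulton}, Lemmas~A.2.1
and~A.2.7,
$$\dv(\overline F)\cdot\CC_d(M)=[\operatorname{coker}\overline F]-[\ker\overline F].$$

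Let $\widetilde M$ be the Rees module of $M$, with parameter $\hbar$, and let
$E=\widetilde M/F\widetilde M$, where $F$ is placed in the degree given by its
order. Then $E/\hbar E=\operatorname{coker}\overline F$. Both $F$ and $\hbar$ are
injective on $\widetilde M$, so the snake lemma gives
$\ker(\hbar|_E)\cong\ker\overline F$. This isomorphism is $\gr\sA$-linear, because
conjugation by $F$ is trivial on $\gr\sA$.

Let $E'$ be the $\hbar$-power torsion of $E$. By Noetherianity it is killed by a
power of $\hbar$. The quotient $E/E'$ is the Rees module of a good filtration on
$M/FM$, so
$$[E/\hbar E]=\CC_{d-1}(M/FM)+[E'/\hbar E'].$$
Put $E_j=\hbar^jE'/\hbar^{j+1}E'$. The intersections with the $\hbar^jE'$ filter
$\ker(\hbar|_E)$, and the subquotients are the kernels of the surjections
$\hbar:E_j\to E_{j+1}$. Summing over $j$, we get
$[\ker(\hbar|_E)]=[E_0]=[E'/\hbar E']$. The result follows.
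\end{proof}

\subsection{Multiplicities, II}
\begin{proposition}\label{pr:MultII}
$\CC_{d-1}(M/FM)=\sum_{c\in I\cup\{\red n\}}\CC_{d-1}\bigl(M(\partial_cU)\bigr)$.
\end{proposition}
\begin{proof}
The quotient $M/FM$ is the sum of the $M_\ba$ such that some strand has height
zero. Let $M^c$ be the part where exactly one strand has height zero and this
strand has color $c$. Necessarily $c\in I\cup\{\red n\}$. Since $\sA$ never
lowers heights, $M^c$ is a submodule of $M/FM$. In the quotient by
$\bigoplus_cM^c$, at least two heights vanish. This quotient has growth
$O(h^{d-2})$ and does not contribute. It remains to show that
$\CC_{d-1}(M^c)=\CC_{d-1}(M(\partial_cU))$.

Fix a strand $s_0$ of color $c$, and mark with a prime the objects attached to
$X'=X\setminus\{s_0\}$. If $c=\red n$, we put $D'_n(\xi)=0$. An $\fS$-invariant
vector of $M^c$ is determined by its components with $a_{s_0}=0$, which form an
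arbitrary $\fS'$-invariant family. This identifies $M^c$ with
$F'M(\partial_cU)$ as a vector space.

Let $\ba$ and $\mathbf b$ both have $s_0$ as their only strand of height zero.
Under our identification, $D_k(\xi)$ has matrix entry
$[\fS:\fS']\,D_k(\xi)_{\mathbf b,\ba}$, because the possible choices for the strand
of height zero in the source contribute equally. In formula \eqref{eq:Entry} for
this entry, a nonzero term requires $\sigma\in\fS'$ and
$\mathbf b-\sigma\ba=1_S$ with $S\subset X'$. For such an $S$,
\begin{equation}\label{eq:Kappa}
\kappa_S=\kappa'_S\prod_{r\in S}(w_r-w_{s_0})^{m_{rs_0}}.
\end{equation}
We absorb the extra factor by means of the units
$$\Gamma_\ba=\prod_{r\in X'}\ \prod_{j=1}^{a_r}(j+x_r-x_{s_0})^{m_{rs_0}}\in\fo .$$
They satisfy $\sigma(\Gamma_\ba)=\Gamma_{\sigma\ba}$ for $\sigma\in\fS'$, and
$\Gamma_{\mathbf b}/\Gamma_{\mathbf b-1_S}$ is the value of the extra factor at
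$\mathbf b+x$. The matrix entry is therefore
$\Gamma_{\mathbf b}\,D'_k(\xi)_{\mathbf b,\ba}\,\Gamma_\ba^{-1}$. After twisting the
identification by $\Gamma$, each $D_k(\xi)$ acts as $D'_k(\xi)$, and
$p\in\C[w]^\fS$ acts as $p(w',x_{s_0})$.

The element $x_{s_0}$ is a nilpotent endomorphism of $\partial_cU$. The images of
its powers filter $\partial_cU$, and induce a filtration of $M^c$ by
$\sA$-submodules. The subquotients are spaces $M'=F'M(U')$, where $U'$ is a
subquotient of $\partial_cU$ killed by $x_{s_0}$. On $M'$, the polynomial $p$ acts
as the element $p(w',0)$ of $\sA'$.

Choose a good filtration of $M'$ over $\sA'$, and raise its indices by
$\sum_{r\in X'}m_{rs_0}a_r$ on the part that has the content of $\ba$. By
\eqref{eq:Kappa}, this shift compensates exactly for the difference between the
orders of $D_k(\xi)$ and $D'_k(\xi)$. So each generator of $\sA$ raises the new
filtration by at most its order, and by Proposition~\ref{pr:Gen} we have a
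filtration of $\sA$-module. The associated graded $\mathscr P$-module has not
changed. It is finitely generated, and the parts of given content are finite
dimensional, so the new filtration is good. Hence $M'$ has the same
characteristic cycle over $\sA$ and over $\sA'$.

Finally $M(U')/F'M(U')$ has growth $O(h^{d-2})$, so
$\CC_{d-1}(M')=\CC_{d-1}(M(U'))$. We conclude by summing over the subquotients
$U'$.
\end{proof}

\subsection{End of the proof}
\begin{theorem}\label{th:CC}
For each KLRW module $U$ of type $(\bl,\mu)$, we have
$\CC_d(M(U))=\widehat{[U]}$.
\end{theorem}
\begin{proof}
We use induction on $d$. If $n=0$, then either $U=0$, or $X$ is empty and both
sides are $\dim U$ times a point. Let $n\geq1$. By Proposition~\ref{pr:Support},
$\CC_d(M(U))=\widehat v$ for some $v\in V(\bl)_\mu$. Propositions~\ref{pr:MultI}
and~\ref{pr:MultII}, the induction hypothesis and \eqref{eq:Res} give
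$$\dv(\overline F)\cdot\widehat v=\sum_c\widehat{[\partial_cU]}
=\sum_c\widehat{\partial_c[U]}.$$
By Proposition~\ref{pr:Section}, the right-hand side is
$\dv(\overline F)\cdot\widehat{[U]}$, and $v=[U]$.
\end{proof}

A characteristic cycle has nonnegative integer coefficients. So
Theorems~\ref{th:Webster} and~\ref{th:CC} prove the theorem of the introduction
for $V(\bl)$. The statement for $\C[N]$ follows from the case $n=1$, since each of
the two bases of $\C[N]$ is the union of the images of the corresponding bases of
the $V(\lambda)$ \cite{BKK}.

To obtain the sheaf, let $J\subset\mathscr P$ be the ideal of $\widehat{\cX_\mu}$.
A power of $J$ kills $\gr M(U)$. The $\mathbb N^n$-graded module
$\bigoplus_jJ^j\gr M(U)/J^{j+1}\gr M(U)$ defines a coherent sheaf $\mathcal F_U$ on
$\cX_\mu$, and Theorem~\ref{th:CC} becomes formula \eqref{eq:Main}. When all the
$g_k$ are large, we have an isomorphism of spaces graded by the content
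\begin{equation}\label{eq:Sections}
\Gamma\bigl(\cX_\mu,\ \mathcal F_U\otimes\ell_1^{-g_1}\otimes\cdots\otimes
\ell_n^{-g_n}\bigr)\cong M(U)_{\mathbf g}.
\end{equation}

Positivity reduces the comparison of two basis vectors to that of two integers.
For $n=1$, both bases are indexed by the crystal $B(\lambda)$, and the transition
matrix is unitriangular by a result of Baumann (\cite{Kamnitzer}, sect.~5.1). Let
$U_b$ be the simple module over the cyclotomic KLR algebra $T^\lambda_\mu$ and
$Z_b$ the MV cycle that correspond to $b\in B(\lambda)$.

\begin{corollary}
The dimension of $U_b$ is at least the degree of $\overline{Z_b}$ with respect to
$\mathscr O(1)$. Equality holds if and only if $[U_b]=\langle Z_b\rangle$.
\end{corollary}
\begin{proof}
Apply the linear form
$\sum_{\mathbf i}\partial_{\mathbf i}=v_\lambda^*\circ(\sum_ie_i)^{\rho(\nu)}$ to
\eqref{eq:Main}. It sends $[U_b]$ to $\dim U_b$, and each $\langle Z\rangle$ to the
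positive integer $\deg\overline Z$.
\end{proof}

\section{Preprojective modules}\label{se:Preproj}
Let $M$ be a module of dimension vector $\nu$ over the preprojective algebra
$\Pi$ of the Dynkin diagram of $G$. For $g\geq1$, let $R_g=\C[t]/t^g$ and let
$\mathbb G_g(M)$ be the projective variety of all $\Pi\otimes\C[t]$-submodules of
$M\otimes R_g$. The conjecture in \cite{BKK}, sect.~1.7, is an analog of
\eqref{eq:Sections}. It asserts that there is a coherent sheaf $\mathcal F_M$,
supported on the union of the stable MV cycles of weight $-\nu$, such that
$$\Gamma(\Gr,\mathcal F_M\otimes\mathscr O(g))\cong H^\bullet(\mathbb G_g(M)).$$
These cycles have dimension $\rho(\nu)=\dim M$. The conjecture thus implies that
$\dim H^\bullet(\mathbb G_g(M))=O(g^{\dim M})$.

\begin{theorem}\label{th:Counter}
In type $A_{43}$, for each integer $c$, there is a nonzero $\Pi$-module $M$ such
that $\dim H^\bullet(\mathbb G_g(M))\geq(g+1)^{c\dim M}$ for all $g\geq1$. In
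particular the conjecture is false.
\end{theorem}

We first write a few matrix equations with very many independent nodes, using
Behrend's observation \cite{Behrend} on the strict convexity of spheres. We then
realize them in a variety of submodules, in the spirit of \cite{Reineke}.

\subsection{The equations}
Let $q=5^m$, so that $4(m+1)$ Gaussian integers $v$ satisfy $|v|^2=q$. Let $\Omega$
be the set of Gaussian integers in a square. Let $k$ be the number of pairs $(y,v)$
with $|v|^2=q$ and $y,\,y\pm v\in\Omega$. We take the square so large that
$k\geq m|\Omega|$.

Let $W=\C^\Omega$, and let $D$ and $\overline D$ be the diagonal matrices with
entries $x$ and $\overline x$, for $x\in\Omega$. Consider the following seven
equations in seven matrices $A,B,C,A',B',C',P\in\operatorname{End}(W)\otimes R_g$:
\begin{gather*}
A\overline D=\overline DA-A',\qquad B\overline D=\overline DB-B',\qquad
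C\overline D=\overline DC-C',\\
A'D=DA'-qA,\qquad B'D=DB'-qB,\qquad C'D=DC'-4qC-P,\qquad AB=P.
\end{gather*}
Let $\mathcal S_g$ be the complex variety of solutions. After elimination of $A'$,
$B'$, $C'$ and $P$, the equations say that $A_{xy}=B_{xy}=0$ unless $|x-y|^2=q$,
and that
$$\bigl(|x-z|^2-4q\bigr)\,C_{xz}=\sum_yA_{xy}B_{yz}.$$
If $|x-z|^2\neq4q$, this determines $C_{xz}$. If $|x-z|^2=4q$, only the midpoint
$y$ of $x$ and $z$ can contribute to the sum. We are left with the $k$ equations
$A_{y-v,y}\,B_{y,y+v}=0$, which involve disjoint sets of variables. The variety
$\{(a,b)\in R_g^2\mid ab=0\}$ has the $g+1$ irreducible components
$t^jR_g\times t^{g-j}R_g$. So $\mathcal S_g$ has $(g+1)^k$ irreducible components.

\subsection{The module}
Rename the unknowns $X_1,\ldots,X_7$ and put $X_0=1$. The $j$-th equation has the
form
$$X_{l(j)}\sum_{l=0}^7\Theta_{jl}X_l=\sum_{l=0}^7\Theta'_{jl}X_l,$$
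with constant matrices $\Theta_{jl}$ and $\Theta'_{jl}$. Let $E_0=W^8$ and
$E_1=\cdots=E_7=W^2$, and define $\pi_j,\psi_j:E_0\to E_j$ by
$$\pi_j(v_0,\ldots,v_7)=(v_0,v_{l(j)}),\qquad
\psi_j(v_0,\ldots,v_7)=\Bigl(\sum_l\Theta_{jl}v_l,\ \sum_l\Theta'_{jl}v_l\Bigr).$$
In $E=E_0\oplus\cdots\oplus E_7$, let $U_0,\ldots,U_{21}$ be the eight summands and
the graphs of these fourteen maps.

For $a,b\geq0$, put $M_{a,b}=E$ if $a+b\leq20$ and $M_{a,b}=U_a$ if $a+b=21$. All
other $M_{a,b}$ are zero. Number the vertices of $A_{43}$ from $-21$ to $21$ and
place $M_{a,b}$ at the vertex $a-b$. Let the arrows act by the maps
$M_{a,b}\to M_{a-1,b}$ and $M_{a,b}\to M_{a,b-1}$ that are inclusions when the
target is nonzero. These two families of maps commute, which is the preprojective
relation. We get a $\Pi$-module $M=\bigoplus M_{a,b}$ with
$\dim M\leq253\cdot22\,|\Omega|$.

\begin{proof}[Proof of Theorem~\ref{th:Counter}]
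Let $\C^\times$ act on $M_{a,b}$ with weight $a+b$. This rescales the arrows, so
$\C^\times$ acts on $\mathbb G_g(M)$. The fixed points are the submodules of the
form $\bigoplus M'_{a,b}$ with $M'_{a,b}\subset M_{a,b}\otimes R_g$.

Consider those for which $M'_{a,b}$ has dimension $8g|\Omega|$ if $a+b\leq20$ and
$g|\Omega|$ if $a+b=21$. The spaces of the first kind are then all equal to a single
$E'\subset E\otimes R_g$. The submodules $E'_j$ chosen in the eight summands
$E_j\otimes R_g$ satisfy $E'=\bigoplus E'_j$, by dimension. The submodule chosen in
the graph of $\pi_j$ or $\psi_j$ projects injectively into $E'_0$, hence onto it.
It is thus unique, and it exists if and only if this map sends $E'_0$ into $E'_j$.

Impose the open condition that $E'_0$ projects isomorphically onto the first factor
$W\otimes R_g$. Then $E'_0$ is the graph of a tuple $(X_1,\ldots,X_7)$. The condition
on $\pi_j$ says that $E'_j$ is the graph of $X_{l(j)}$, and the condition on
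$\psi_j$ is the $j$-th equation. So $\mathcal S_g$ is isomorphic to an open subset
of the fixed locus, which therefore has at least $(g+1)^k$ irreducible components.

The fundamental classes of the irreducible components of a projective variety are
linearly independent in its homology. By the localization theorem, the total Betti
number of $\mathbb G_g(M)$ is at least that of the fixed locus. Hence
$\dim H^\bullet(\mathbb G_g(M))\geq(g+1)^{m|\Omega|}$, and it suffices to take
$m\geq253\cdot22\,c$.
\end{proof}

\end{document}
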